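# Counterexamples to the factorization and commutative equivalence conjectures for finite maximal codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every finite alphabet with at least two letters, we construct a finite maximal code that is not commutatively equivalent to a prefix code. This disproves the commutative equivalence conjecture, and therefore also Schützenberger's factorization conjecture. We also construct a finite maximal code that is commutatively prefix but not factorizing. The method, a clique exchange in the free monoid, resembles a clique-counting principle for circulant graphs. All proofs can be checked by hand.

## 1. Introduction

Let $A$ be a finite alphabet. A set $C\subseteq A^+$ is a *code* if every word has at most one factorization into words of $C$. It is *maximal* if no code over $A$ properly contains it. It is a *prefix code* if none of its words is a proper prefix of another.

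The *content* of a word records how often each letter occurs in it. A code is *commutatively prefix* if there is a content-preserving bijection from it onto a prefix code.

We identify a set of words with the sum of its elements, and write $1$ for the empty word. A finite maximal code $C$ is *factorizing* if there are finite sets $U,V\subseteq A^*$ with
$$C-1=U(A-1)V \tag{1}$$
in the noncommutative polynomial ring $\mathbb Z\langle A\rangle$.

Two central conjectures in the theory of codes go back to Schützenberger's work in the 1960s and to Perrin and Schützenberger [9, 12]. See [1, Chapter 14] and [7] for their history.

**Factorization conjecture.** Every finite maximal code is factorizing.

**Commutative equivalence conjecture.** Every finite maximal code is commutatively prefix.

The first implies the second. The second would mean that a finite maximal code can always be replaced by a prefix code at no cost, whatever the transmission costs of the letters.

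### Previous results

- Schützenberger [12] proved that $C-1$ is divisible by $A-1$ when the letters commute.
- Reutenauer [11] proved the strongest general result: (1) always holds for some $U,V\in\mathbb Z\langle A\rangle$, possibly with negative coefficients.
- The factorization conjecture holds over $\{a,b\}$ when each codeword contains at most one $b$ (Restivo [10]), or at most three (De Felice [5]). Further cases appear in [6].
- Commutative equivalence was also conjectured for codes that need not be maximal [3, 9]. Shor [13] disproved that version. His code is not maximal, and it is not known to lie in a finite maximal code.
- Recent work treats weaker statements. Zhang and Shum [14], De Felice [7] and Cordero [4] proved cases of the triangle conjecture using factorizations of cyclic groups. Kraizberg [8] obtained a weak form of commutative equivalence.

### New results

We disprove both conjectures.

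**Theorem A.** *Over every finite alphabet with at least two letters there is a finite maximal code that is not commutatively prefix, and hence not factorizing. Over $\{a,b\}$ there is one with $1969$ words, each of length at most $58$.*

The factorization conjecture remains false if the code is assumed to be commutatively prefix.

**Theorem B.** *There is a finite maximal code over $\{a,b\}$, with $154$ words, that is commutatively prefix but not factorizing.*

**Corollary C.** *Let the letters $a,b$ have positive costs $\alpha,\beta$. Suppose that $\alpha/\beta$ is irrational, or equals $r/s$ in lowest terms with $r,s>58$. Then there is a finite source for which the binary code of Theorem A has minimum expected cost among all codes, while every prefix code has strictly larger expected cost.*

### Method

Our exchange step resembles the argument of Boros, Gurvich and Milanič [2, Theorem 1] characterizing the circulants in which every maximal clique meets every maximal stable set. A clique $K$ and a stable set $I$ meet at most once. In a circulant of order $n$, their translates meet $|K||I|/n$ times on average. So the translates always meet exactly when $|K||I|=n$. In such an exact system, a clique can therefore be replaced by any other clique of the same size.

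Section 3 gives a version of this principle for the free monoid. Left translations replace rotations, and Kraft weight replaces size. Exchanging one clique for another of equal weight then turns a finite maximal code into a new one.

The free monoid has one new feature: two translates of a tile can overlap in a finite nonempty set. Such an overlap does not affect unique decipherability, but it can produce a negative coefficient in (1). Section 4 constructs such an overlap. Section 5 chooses the words so that the negative coefficient survives when the letters commute.

We use the clique and stable set viewpoint of [2] rather than any of its theorems. The only outside result on codes needed in the proofs is the Kraft–McMillan inequality.

## 2. Preliminaries

We work in the ring $\mathbb Z\langle\langle A\rangle\rangle$ of noncommutative formal series. The coefficient of a word $w$ in $f$ is written $(f,w)$, and $f\le g$ means coefficientwise inequality. Series with constant term $1$ are invertible. If $(f,1)=0$, put $f^*=(1-f)^{-1}$.

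Thus $A^*$ is the sum of all words. A polynomial $C\ge0$ with $(C,1)=0$ is a code exactly when $C^*\le A^*$.

Let $\lambda$ be a positive probability distribution on $A$, extended multiplicatively to words and linearly to polynomials. The *Kraft–McMillan inequality* states that $\lambda(C)\le1$ for every finite code $C$ [1, Chapter 2]. In particular, a finite code with $\lambda(C)=1$ is maximal. We write $\pi$ for the uniform distribution and call $\pi(f)$ the *weight* of $f$.

Let $\bar f$ be the image of $f$ when the letters are made to commute. For a finite code $C$, define the commutative power series
$$h_C=\frac{1-\bar C}{1-\bar A}.$$
The next criterion is classical [1, Chapter 14].

**Lemma 1.** *A finite code $C$ is commutatively prefix if and only if $h_C\ge0$.*

*Proof.* If $Y$ is a prefix code, then $(1-Y)A^*$ is the set of words having no prefix in $Y$. So $\bar C=\bar Y$ implies $h_C\ge0$.

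Conversely, let $h_C\ge0$. Suppose the words of $C$ of length less than $n$ have been matched with a prefix code $Y$, preserving content. Let $\mu$ be a commutative monomial of degree $n$. The number of words of content $\mu$ having no prefix in $Y$ is
$$(h_Y,\mu)=(h_C,\mu)+(\bar C,\mu)\ge(\bar C,\mu).$$
So the matching extends to the words of length $n$. ∎

If (1) holds, then $h_C=\bar U\bar V$. Hence factorizing codes are commutatively prefix.

## 3. Exchanging cliques

Let $X,P,S\ge0$ be nonzero polynomials such that
$$1-X=P(1-A)S,\qquad (X,1)=0. \tag{2}$$
Both $P$ and $S$ then have constant term $1$. Put $T=X^*P$. Inverting (2) gives the first of the following identities, and the definition of $T$ gives the second:
$$ST=A^*,\qquad XT=T-P. \tag{3}$$
Since $0\le X^*\le T\le ST=A^*$, the series $T$ is an infinite set of words. By (3), its translates $sT$, for $s\in S$, partition $A^*$.

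Call a polynomial $K\ge0$ a *clique* if $(KT,w)\le1$ for all but finitely many words $w$. Equivalently, $K$ is a finite clique of the graph on $A^*$ in which $u$ and $v$ are adjacent when $uT\cap vT$ is finite.

Adjacency in this graph is invariant under left translation. For a one-letter alphabet and a set $T$ of period $n$ with residue set $I$, the graph is the lift of the circulant with distance set $\mathbb Z_n\setminus(I-I)$. In that circulant $I$ is a stable set.

The analogue of the bound $|K||I|\le n$ is that every clique satisfies $\pi(K)\le\pi(S)$. To see this, put $\pi_\theta(w)=\theta^{|w|}\pi(w)$ for $0<\theta<1$. Then
$$\pi_\theta(S)\pi_\theta(T)=\frac1{1-\theta},\qquad \pi_\theta(K)\pi_\theta(T)\le\frac1{1-\theta}+O(1),$$
and we let $\theta\to1$. Thus $S$ is a clique of maximum weight. The next lemma says that any other clique of maximum weight can replace it.

**Lemma 2 (exchange).** *Assume (2). Let $p$ be a nonempty word with $pS\le X$, and let $R$ be a clique with $\pi(R)=\pi(S)$. Then*
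$$C=X-pS+pR$$
*is a finite maximal code.*

*Proof.* We have $C\ge0$ and $(C,1)=0$. By (3),
$$CT=T-P-p\,(A^*-RT).$$
Since $R$ is a clique, there is an $\ell$ such that $(CT,w)\le(T,w)$ whenever $|w|\ge\ell$.

Fix $t\in T$ with $|t|\ge\ell$. We claim that
$$(C^*,u)\le(T,ut)\qquad\text{for every word }u.$$
This holds for $u=1$. For $u\ne1$, induction on length gives
$$(C^*,u)=\sum_{u=cv}(C,c)(C^*,v)\le\sum_{u=cv}(C,c)(T,vt)\le(CT,ut)\le(T,ut),$$
where the sums run over factorizations with $c\neq1$. This proves the claim. Hence $C\le C^*\le A^*$, so $C$ is a set and a code.

Finally, (2) gives $\pi(X)=1$. Since $\pi(R)=\pi(S)$, we get $\pi(C)=1$. Thus $C$ is maximal. ∎

## 4. A clique whose tiles overlap

The construction uses the following data:

- a finite prefix code $L$, partitioned as $L=G\sqcup B\sqcup F\sqcup D$, where $G=yA$ for some word $y$;
- subsets $B_0\subseteq B$ and $E\subseteq FB$;
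- a word $p\in D$.

The sets $F$ and $E$ may be empty. We require two inclusions of sets:
$$AG\subseteq B_0D, \tag{H1}$$
$$AE\subseteq B_0D\cup B_0DB. \tag{H2}$$

Let $P$ be the set of proper prefixes of words of $L$, including the empty word. Define
$$S=(1+G)(1+B)+E,\qquad Q=y\,(B_0P-1).$$

**Proposition 3.** *Under (H1) and (H2), the polynomial*
$$C=1+(P+pQ)(A-1)S \tag{4}$$
*is a finite maximal code.*

*Proof.* Put
$$X=1+P(A-1)S,\qquad R=S+Q(A-1)S,$$
so that $C=X-pS+pR$. We check the hypotheses of Lemma 2.

*Step 1: $X\ge DS$.* Since $P$ is prefix-closed, the polynomial $Z=1+P(A-1)$ is the set $PA\setminus P$. This set contains $L$, because $L$ is a prefix code. Since $1+B\le S$, we also have
$$S-1=B+G(1+B)+E\le(B+G+F)S.$$
Therefore
$$X=ZS-(S-1)\ge LS-(B+G+F)S=DS. \tag{5}$$
In particular $X\ge pS\ge0$. The constant term of $X$ is zero, so (2) holds. Let $T=X^*P$ as in Section 3.

*Step 2: $R\ge0$.* From $P(A-1)S=X-1$ we get
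$$R=S+y\bigl(B_0X-B_0-AS+S\bigr).$$
Now $AS=A(1+B)+AG(1+B)+AE$. The term $yA(1+B)=G(1+B)$ cancels the same term in the first summand $S$. This leaves
$$R=(1+B+E)+y\,(S-B_0)+y\,\bigl(B_0X-AG(1+B)-AE\bigr). \tag{6}$$

The first two summands are nonnegative. For the third, note that factorization over $L$ is unique. So the product $GB$ is unambiguous, and the sets $G$, $GB$ and $E$ are pairwise disjoint. Hence $AG(1+B)+AE$ has all its coefficients in $\{0,1\}$. By (H1), (H2) and (5),
$$AG(1+B)+AE\le B_0D(1+B)\le B_0DS\le B_0X.$$
Thus $R\ge0$.

*Step 3: $R$ is a clique of the same weight as $S$.* By (3),
$$RT=A^*+Q(A-1)A^*=A^*-Q. \tag{7}$$
As $Q$ is a polynomial, $R$ is a clique. As $\pi(A)=1$, we have $\pi(R)=\pi(S)$. Lemma 2 now applies. ∎

Since $(Q,y)=-1$, equation (7) shows that the word $y$ is covered twice. Indeed, $R$ contains both $1$ and $y$, and the tiles $T$ and $yT$ meet in the single word $y$.

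*Remark.* Steps 1 and 2 show that $C\ge0$. The conclusion then also follows from a theorem of Reutenauer [11], restated in [7]: if $C\ge0$ is a polynomial with zero constant term that satisfies (1) for some $U,V\in\mathbb Z\langle A\rangle$, then $C$ is a finite maximal code.

## 5. Proof of Theorem A

Fix distinct letters $a,b\in A$. Take
$$y=b^7a^3,\qquad p=a^4,\qquad e=b^2a^4,\qquad z=b^4a^3b^3a^4,$$
and
$$\begin{aligned}
G&=b^7a^3A, & B_0&=(A\setminus\{b\})\,b^4\ \cup\ \{\,b^5a^3b^3,\ b^8\,\},\\
D&=a^3A\ \cup\ b^3a^3A, & B&=B_0\cup\{e\},\\
F&=\{b^4a^3b\}, & E&=\{z\}.
\end{aligned}$$
We have $z=(b^4a^3b)\,e$, so $E\subseteq FB$. Also $p\in D$.

**The set $L$ is a prefix code.** The words of $L$ not beginning with $b$ are those of $a^3A$ and $(A\setminus\{b\})b^4$. None of these is a prefix of another. The remaining words form six groups:
$$b^2a^4,\qquad b^3a^3A,\qquad b^4a^3b,\qquad b^5a^3b^3,\qquad b^7a^3A,\qquad b^8.$$
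The groups begin with the pairwise incomparable prefixes $b^2a$, $b^3a$, $b^4a$, $b^5a$, $b^7a$ and $b^8$. Within a group, all words have the same length.

**Conditions (H1) and (H2) hold.** For letters $t\ne b$ and $t'\in A$,
$$\begin{aligned}
t\,y\,t'&=(tb^4)(b^3a^3t')\in B_0D, & b\,y\,t'&=(b^8)(a^3t')\in B_0D,\\
t\,z&=(tb^4)(a^3b)(b^2a^4)\in B_0DB,\qquad & b\,z&=(b^5a^3b^3)(a^4)\in B_0D.
\end{aligned}$$

By Proposition 3, formula (4) defines a finite maximal code $C$.

**A negative coefficient.** The word $py$ has content $a^7b^7$, so (4) gives
$$h_C=\bar P\bar S+a^7b^7\bigl(\bar B_0\bar P\bar S-\bar S\bigr).$$
We compute the coefficient of $a^{14}b^{14}$. Words containing a letter other than $a$ or $b$ do not contribute.

1. *The coefficient of $a^{14}b^{14}$ in $\bar P\bar S$ is $0$.* Every word of $P$ has at most three $a$'s, and every word of $S$ has at most eight.

2. *The coefficient of $a^7b^7$ in $\bar S$ is $1$.* The word $z$ has this content. The words of $1+B+G$ have at most four $a$'s, and those of $GB$ have at least nine $b$'s.

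3. *The coefficient of $a^7b^7$ in $\bar B_0\bar P\bar S$ is $0$.* Suppose that $uws$ has this content, with $u\in B_0$, $w\in P$ and $s\in S$. Both $b^8$ and $b^5a^3b^3$ have eight $b$'s. So $u=ab^4$, and $ws$ has content $a^6b^3$. The only words of $S$ with at most three $b$'s are $1$ and $e$.
   - If $s=1$, then $w$ has six $a$'s, which is impossible.
   - If $s=e$, then $w$ has content $a^2b$. But the words of length three in $P\cap\{a,b\}^*$ are $aaa$, $abb$, $bba$ and $bbb$, and none has this content.

Consequently
$$(h_C,\ a^{14}b^{14})=-1.$$
By Lemma 1, $C$ is not commutatively prefix. Hence it is not factorizing.

**Size of the binary code.** For $A=\{a,b\}$,
$$P=\{b^i:0\le i\le7\}\ \cup\ \{b^ia^j:i\in\{0,2,3,4,5,7\},\ 1\le j\le3\}\ \cup\ \{ab,\ ab^2,\ ab^3,\ b^5a^3b,\ b^5a^3b^2\}.$$
So $|P|=31$, $|B_0|=3$ and $|S|=3\cdot5+1=16$. Setting $a=b=1$ in (4) gives
$$|C|=1+(31+3\cdot31-1)\cdot16=1969.$$
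The degrees of $py$, $B_0$, $P$ and $S$ are $14$, $11$, $10$ and $22$. Thus $\deg C\le14+11+10+1+22=58$. ∎

## 6. Proof of Theorem B

Let $A=\{a,b\}$. Take $y=baa$, $p=bab$, $F=E=\varnothing$, and
$$G=\{baaa,\ baab\},\qquad B=B_0=\{ab,\ bb\},\qquad D=\{aaa,\ aab,\ bab\}.$$
These seven words form a prefix code, and $P=\{1,a,b,aa,ba,baa\}$. Condition (H1) holds because $AG=(Ab)(aaA)$, and (H2) is vacuous.

Let $C$ be the finite maximal code (4), and let $X$ and $T$ be as in the proof of Proposition 3. Here $S=(1+G)(1+B)$, and
$$|C|=1+(6+2\cdot6-1)\cdot9=154.$$

### The code is commutatively prefix

We have $\bar G=\bar B\,a^2\le\bar B\bar P$. Hence
$$(\bar B\bar P-1)\bar S=(1+\bar B)\bigl(\bar B\bar P(1+\bar G)-\bar G-1\bigr)\ge-(1+\bar B).$$
The word $py$ has content $a^3b^3$, so
$$h_C\ge\bar P\bar S-a^3b^3(1+\bar B).$$
The right side is nonnegative, because $ba\in P$ and $baab\,(1+B)\le S$. By Lemma 1, $C$ is commutatively prefix.

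### The code is not factorizing

Put $q=aab$. Since $q\in D\setminus\{p\}$, inequality (5) gives $qS\le X-pS\le C$. In particular, $q$ belongs to both $X$ and $C$.

**Claim.** *For every word $r$ and all sufficiently large $N$, we have $rq^N\in SC^*$.*

Every suffix of $q^N$ of length at least two has one of the forms $q^j$, $ab\,q^j$ or $baab\,q^j$. We have $q^j\in X^*\subseteq T$, and both $ab$ and $baab$ lie in $S\setminus\{1\}$. The tiles $sT$, for $s\in S$, are disjoint. So only suffixes of the first form lie in $T$.

By (3) and (4), $CT=T-(P+pQ)$. Choose $\ell\ge\deg C+2$ so that every word of $T$ longer than $\ell$ lies in $CT$. Write $rq^N=st$ with $s\in S$ and $t\in T$, where $N$ is large enough that $|t|>\ell$ and $3N\ge\ell$.

Remove codewords of $C$ from the left of $t$, keeping the remainder in $T$, until the remainder first has length at most $\ell$. It is then a suffix of $q^N$ of length at least two that lies in $T$. So it is a power of $q$, and therefore $t\in C^*$. This proves the claim.

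Now suppose that $C-1=U(A-1)V$ for finite sets $U,V$. Both contain $1$. Put $T'=C^*U$. As in (3), $VT'=A^*$, so every word has exactly one factorization
$$v\,c_1\cdots c_k\,u,\qquad v\in V,\quad c_i\in C,\quad u\in U.$$

Fix a power $x=q^m$ longer than every word of $V$, and consider this factorization of $xw$ for an arbitrary word $w$. The product $vc_1\cdots c_k$ can be shorter than $x$ only for finitely many $w$; call the set of these words $H$. For every other $w$ there is a first index $i\ge1$ with $|vc_1\cdots c_i|\ge|x|$. Splitting the factorization at that index gives
$$A^*=H+KT'. \tag{8}$$
Here $K$ is the polynomial in which $(K,r)$ counts the tuples $(v,c_1,\dots,c_i)$ satisfying
$$|vc_1\cdots c_{i-1}|<|x|,\qquad vc_1\cdots c_i=xr.$$

The tuples $(1,q,\dots,q,qs)$, for $s\in S$, show that $K\ge S$. Suppose that $K\ge S+r$ for some word $r$. Since $T'\ge C^*$, the claim shows that $rq^N$ has coefficient at least $2$ in $KT'$ for large $N$. This contradicts (8). Therefore $K=S$.

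Since $T'=V^{-1}(1-A)^{-1}$, multiplying (8) on the right by $(1-A)V$ yields
$$S=WV,\qquad\text{where } W=1+H(A-1).$$
So, in $\mathbb Z[a,b]$, the polynomial $\bar W$ divides
$$\bar S=(1+a^3b+a^2b^2)(1+ab+b^2).$$

Both factors are irreducible. The first is a primitive quadratic in $b$ whose discriminant $a^2(a^4-4)$ is not a square in $\mathbb Q(a)$. The second is linear in $a$ with coprime coefficients. So $\bar W$ is, up to sign, the product of a subset of these two factors.

At $a=b=\tfrac12$ the two factors equal $\tfrac98$ and $\tfrac32$, while $\bar W$ equals $1$. Hence $\bar W=1$. It follows that $\bar H=0$, so $H$ is empty and $V=S$.

Comparing with (4) and cancelling the invertible series $(A-1)S$ gives $U=P+pQ$. But $(P+pQ,\,py)=-1$, whereas $U$ is a set. This contradiction proves Theorem B. ∎

## 7. Proof of Corollary C

Let $C$ be the binary code of Theorem A, and let $\kappa(w)$ denote the total cost of the letters of $w$. Choose $\rho\in(0,1)$ with $\rho^\alpha+\rho^\beta=1$, and put $\lambda(w)=\rho^{\kappa(w)}$. Then $\lambda(A)=1$, so (4) gives $\lambda(C)=1$.

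Take the source whose symbols are indexed by $c\in C$, with probabilities $\lambda(c)$. Let $(w_c)_{c\in C}$ be any code for this source. The inequality $\ln x\ge1-1/x$ and the Kraft–McMillan inequality give
$$\ln(1/\rho)\sum_{c}\lambda(c)\bigl(\kappa(w_c)-\kappa(c)\bigr)
=\sum_c\lambda(c)\ln\frac{\lambda(c)}{\lambda(w_c)}
\ge\sum_c\bigl(\lambda(c)-\lambda(w_c)\bigr)\ge0.$$
So $C$ is optimal. Any other optimal code must have $\kappa(w_c)=\kappa(c)$ for every $c$.

Suppose that $c$ and $w_c$ have equal costs but different contents $a^ib^j$ and $a^{i'}b^{j'}$. Then
$$(i-i')\alpha=(j'-j)\beta\ne0.$$
So $\alpha/\beta$ is rational, say $r/s$ in lowest terms, and $s\mid i-i'$ and $r\mid j-j'$. One of $i-i'$ and $j-j'$ is positive, and it is at most $|c|\le58$. This contradicts $r,s>58$.

Thus every optimal code has the same contents as $C$. By Theorem A, none is a prefix code. ∎

**Scope.** These examples do not decide the triangle conjecture, a weaker statement concerning only the codewords in $a^*ba^*$. They also leave open whether Shor's code lies in a finite maximal code.
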